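\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\beta_{\rm eff}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Exact vortex corrections]{Exact vortex corrections for the $2d$ Villain model and the maximum of the integer-valued Gaussian free field}
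\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the decay exponent of the $2d$ Villain model at every inverse temperature $\beta$. Throughout the BKT phase, critical point included,
\[
\langle\sigma_0\cdot\sigma_x\rangle_\beta=|x|^{-\frac1{2\pi\be}+o(1)},
\]
where $\be$ is the effective temperature of the dual integer-valued Gaussian free field. In particular the critical exponent is $1/4$. We also show, for every $\beta$, that the maximum of this field in a box of size $n$ is $(\sqrt{2\be/\pi}+o(1))\log n$. Finally, we prove that as $\beta\to\infty$
\[
\beta-\be\sim 8\pi^2\beta^2e^{-\pi^2\beta},\qquad f^{Coul}(\beta)\sim4e^{-\pi^2\beta},
\]
where $f^{Coul}$ is the free energy of the Coulomb gas. This settles a conjecture of Garban and Sep\'ulveda.
\end{abstract}

\maketitle

\section{Introduction}

The $2d$ Villain model is the superposition of a Gaussian spin wave and an independent Coulomb gas of vortices. The spin wave alone forces the two-point function to decay with exponent at least $1/(2\pi\beta)$ \cite{MS}, and at low temperature the decay is indeed polynomial \cite{FS}. Garban and Sep\'ulveda \cite{GS} proved that the vortices change the exponent: for $\beta>1$ it is at least
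\begin{equation}\label{e.GS}
\frac1{2\pi\beta}\big(1+\beta e^{-2\pi^2\beta}\big).
\end{equation}
They obtained a similar gain for the maximum of the dual integer-valued Gaussian free field (IV-GFF). Following the renormalisation group picture of \cite{JKKN}, they conjectured that the true correction is $e^{-\pi^2\beta+o(\beta)}$.

Much has been proved since. At large $\beta$, the IV-GFF has a Gaussian scaling limit \cite{BPR}. Park and Wu \cite{PW} showed that the two-point function is then asymptotic to $C|x|^{-1/(2\pi\be)}$, with $\be=\beta+O(e^{-c\beta})$ for some $c>0$. A preprint of OpenAI \cite{O1} extends the Gaussian limit of the heights to the whole rough phase, but identifies the spin exponent only at large $\beta$. The obstacle is that a spin correlation is a defect in the height function, and smooth averages of the heights do not determine its cost.

In this paper we compute the spin exponent and the leading order of the maximum at all temperatures, and we find the exact size of the vortex correction at low temperature.

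\subsection{Main results.}
We keep the normalisations of \cite{GS}. The Villain model has edge weights $\sum_{m\in\Z}e^{-\beta(\dd\theta(e)+2\pi m)^2/2}$, and $\E^{Vil}_\beta$ denotes its limit on $\Z^2$ along free boxes. The IV-GFF $\Psi$ has weight $e^{-|\dd\Psi|^2/2\beta}$. Consider it on $Q_L=\{1,\dots,L\}^2$ with free boundary conditions, let $X_L$ be the sum of $\dd\Psi$ over the horizontal edges, and set
\[
\beta_L:=\frac{\Var X_L}{L(L-1)},\qquad b_L:=\Big(1-\frac1L\Big)\beta_L+\frac\beta L,\qquad \be:=\lim_{L\to\infty}\beta_L=\inf_L b_L .
\]
The last equality is checked in Section \ref{s.upper}. Up to a factor $4\pi^2$, $\be$ is the coefficient constructed in \cite{O1}.

\subsubsection{Villain model.}
\begin{theorem}\label{t.spin}
For every $\beta>0$ and every integer $k\ne0$,
\[
\lim_{|x|\to\infty}\frac{-\log\E^{Vil}_\beta[\cos k(\theta_0-\theta_x)]}{\log|x|}=\frac{k^2}{2\pi\be}\in(0,\infty].
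\]
Moreover, for every $L\geq 2$ the correlation is at most $C(\beta,k,L)\,|x|^{-k^2/(2\pi b_L)}$.
\end{theorem}

Thus the effective inverse temperature $\hat\beta_{\rm eff}$, defined in \cite{GS} by a $\limsup$, is a limit and equals $\be$. Let $\beta_c$ be the roughening point of the IV-GFF. By \cite[Theorem 1.1 and the paragraph following it]{O1}, $\be=0$ for $\beta<\beta_c$, $\be>0$ for $\beta\ge\beta_c$, and $\be(\beta_c)=2/\pi$. This gives the following.

\begin{corollary}
The two-point function of the Villain model decays polynomially if and only if $\beta\geq\beta_c$, and
$\E^{Vil}_{\beta_c}[\cos(\theta_0-\theta_x)]=|x|^{-1/4+o(1)}$.
\end{corollary}

\begin{remark}
The link between delocalisation and slow decay goes back to \cite{AHPS}. For the cosine XY model at its critical point, the exponent $1/4$ is proved in \cite{O2} and the logarithmic correction in \cite{O3}. These are the closest results to Theorem \ref{t.spin} outside the perturbative regime. They glue partition functions of annuli, whereas we use level sets. We do not remove the $o(1)$ from the exponent: at large $\beta$ the asymptotics of \cite{PW} are finer in this respect.
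\end{remark}

\subsubsection{Maximum of the IV-GFF.}
\begin{theorem}\label{t.max}
Let $\beta>0$, and let $\Psi_n$ be the IV-GFF on $\Lambda_n=[-n,n]^2\cap\Z^2$ with zero boundary conditions. Then, in probability,
\[
\frac{\max_{\Lambda_n}\Psi_n}{\log n}\longrightarrow\sqrt{\frac{2\be}{\pi}} .
\]
\end{theorem}
The earlier results are a lower bound of order $\log n$ at large $\beta$ \cite{W} and the upper bound of \cite{GS}.

\subsubsection{The vortex correction at low temperature.}
Let $f^{Coul}(\beta)$ be the free energy per site of the lattice Coulomb gas, recalled in Section \ref{ss.dual}.

\begin{theorem}\label{t.low}
There is $c>0$ such that, as $\beta\to\infty$,
\[
\beta-\be=8\pi^2\beta^2e^{-\pi^2\beta}\big(1+O(e^{-c\beta})\big),\qquad
f^{Coul}(\beta)=4e^{-\pi^2\beta}\big(1+O(e^{-c\beta})\big).
\]
\end{theorem}
Theorems \ref{t.spin} and \ref{t.low} prove both parts of \cite[Conjecture 1]{GS}. They replace the bound \eqref{e.GS} by the exact exponent, which is $\frac1{2\pi\beta}(1+(8\pi^2+o(1))\beta e^{-\pi^2\beta})$.

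\begin{remark}
The lower bounds in Theorems \ref{t.spin} and \ref{t.max} use one result of \cite{O1}, stated below as Theorem \ref{t.input}. The upper bounds and Theorem \ref{t.low} do not depend on it.
\end{remark}

\subsection{Idea of the proof.}
The upper bounds come from cutting the height function into free squares.

For the lower bound on the two-point function, we cut the spin system along a flow line. A reflection turns the correlation into the probability that the two sides of a long channel are not connected below height $1/2$. This event is increasing, so FKG lets us treat each range of scales separately. On one range we use a change of measure for the continuum GFF. The delicate point is that $1/2$ is not a possible height. Behind a level line of height $1/2$, the field might choose to behave as if its boundary value were $0$ or $1$. We exclude this by showing that sign clusters are thin. The same description of level sets gives a branching argument for the maximum.

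For Theorem \ref{t.low}, we split the charges into neutral molecules in the manner of \cite{FS}. Distinct molecules are almost orthogonal for the Coulomb energy, so essentially all their self-energy can be extracted. Shearer's measure from the Lov\'asz local lemma then takes the place of the Fr\"ohlich--Spencer expansion.

\subsection{Organization of the paper.}
Section \ref{s.prel} collects the tools, and Section \ref{s.upper} proves the upper bounds. Level sets are studied in Section \ref{s.level}. They are applied to the Villain model in Section \ref{s.lower} and to the maximum in Section \ref{s.max}. Section \ref{s.low} proves Theorem \ref{t.low}.

\section{Preliminaries}\label{s.prel}

\subsection{Gaussian measures on lattices.}
For a lattice $\cL\subset\R^N$ of any rank, let $\E_\cL$ refer to the law on $\cL$ proportional to $e^{-|\ell|^2/2\beta}$, and put
\[
f_\cL(z)=\sum_{\ell\in\cL}e^{-|\ell+z|^2/2\beta}\Big/\sum_{\ell\in\cL}e^{-|\ell|^2/2\beta}\le1 .
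\]
The following facts come from Poisson summation and the inequalities of Regev and Stephens-Davidowitz \cite{RSD}; see also \cite{AHPS}. Here $X$ is a linear form.
\begin{enumerate}[(L1)]
\item $\Var X\le2\log\E_\cL e^X$, and the latter is at most the variance of $X$ under the continuous Gaussian on the span of $\cL$.
\item A linear tilt of the law can only increase its covariance matrix.
\item $f_\cL(z)$, $\E_\cL e^X$ and $\Var X$ decrease on passing to a sublattice. The last two also decrease when the quadratic form increases.
\item $f_\cL(kz)\ge f_\cL(z)^{k^2}$ for $k\in\Z$, and $\sqrt{-\log f_\cL}$ is $(2\beta)^{-1/2}$-Lipschitz.
\end{enumerate}
For (L4), note that $F=-\log f_\cL$ satisfies $F(y+z)+F(y-z)\le2F(y)+2F(z)$ by \cite{RSD}. Also $F\ge0$ and $\operatorname{Hess}F\le\beta^{-1}$, whence $|\nabla F|^2\le2F/\beta$.

\subsection{Duality.}\label{ss.dual}
Identify each edge with its dual edge. Take a free box for the spins, and let $\cL$ be the lattice of gradients of integer functions on its faces, equal to zero outside. If $J$ is the unit current along a path from $0$ to $x$, Fourier expansion gives
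\begin{equation}\label{e.dual}
\E^{Vil}[\cos k(\theta_0-\theta_x)]=f_\cL(kJ).
\end{equation}
The Coulomb gas on $Q_L$ lives on neutral $q\in\Z^{Q_L}$ and has weight $\exp(-2\pi^2\beta\ip q{(-\Delta_{Q_L})^{-1}q})$, where $\Delta_{Q_L}$ is the free Laplacian. Let $Z_L$ be its partition function, so that $f^{Coul}=\lim L^{-2}\log Z_L$. Write $x_1$ for the first coordinate. Poisson summation (see \cite[Section 5]{GS}) gives
\begin{equation}\label{e.coul}
\beta-\beta_L=\frac{4\pi^2\beta^2}{L(L-1)}\Var^{Coul}_{Q_L}\ip q{x_1}.
\end{equation}

\subsection{The metric graph.}
For a finite $V\subset\Z^2$, regard the edges meeting $V$ as unit segments. Each edge leaving $V$ ends at its own boundary point. Extend $\Psi$ to a continuous function $\widetilde\Psi$ by independent Brownian bridges of variance $\beta$ per unit length, as in \cite{Lu}. After a cluster of a level set has been explored, the rest is a field of the same kind, on a graph with some shortened boundary edges. The field satisfies the FKG inequality and is stochastically increasing in its boundary values, also under linear tilts.

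Let $a\in\frac12\Z$, and let $O$ be the metric graph with a closed set removed. Write $\varphi^O$ for the field on $O$ with boundary value $a$, minus $a$, extended by zero. Its law is symmetric. It lies stochastically between $\Psi^O-\frac12$ and $\Psi^O+\frac12$, where $\Psi^O$ has boundary value $0$. Let $G_O$ be the Green function of $O$. By (L1), for $f\ge0$,
\begin{equation}\label{e.dom}
\|\ip{\varphi^O}f\|_{L^4}\le C\big(\ip f{G_Of}^{1/2}+\ip1f\big).
\end{equation}
A \emph{sign cluster} is a component of $\{\varphi^O\neq0\}$. Given $|\varphi^O|$, the signs of these clusters are independent and uniform. We also use absolute-value monotonicity (cf.\ \cite{LO}):
\begin{enumerate}
\item[(M)] The absolute values at the vertices and the set of edges on which $\varphi^O$ does not vanish are jointly stochastically increasing in $O$.
\end{enumerate}
Indeed, given the absolute values $t_v$, these edges form an FK-Ising model with couplings $t_ut_v/\beta$. The law of $(t_v)$ is a product of single-site weights times the corresponding Ising partition function. Enlarging $O$ adds couplings and lowers the single-site masses, so Griffiths' inequality and Holley's criterion apply.

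\subsection{The Gaussian input.}
For $u\in C_c^\infty(\R^2)$ put $Y_u=\ip{\dd\Psi}{\dd[u(\cdot/n)]}$. We need the following special case of the Dirichlet scaling limit in \cite[Section 3]{O1}.

\begin{theorem}[\cite{O1}]\label{t.input}
Let $u\in C_c^\infty((-1,1)^2)$. For the IV-GFF on $\Lambda_n$ with zero boundary conditions, $\Var Y_u\to\be\int|\nabla u|^2$.
\end{theorem}

\section{Upper bounds}\label{s.upper}

Tile $\Z^2$ by translates $Q$ of $Q_L$. Let $Q^+$ be the set of the $2L^2$ edges whose left or lower endpoint is in $Q$. Let $\cL'$ be the lattice of integer $1$-forms, on finitely many such blocks, that are gradients inside each $Q$. Under $\E_{\cL'}$, the squares carry independent free fields and the remaining edges are independent. Every lattice of gradients is a sublattice of such an $\cL'$. Hence (L3) gives $\limsup_N\beta_N\le b_L$ for every $L$, which shows that $\lim\beta_L=\inf b_L$.

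\begin{lemma}\label{l.cut}
We have $\log\E_{\cL'}e^{\ip\ell h}=\sum_Q\lambda_Q(h)$, with $\lambda_Q(h)\le\frac\beta2\sum_{Q^+}h^2$. If on $Q^+$ the form $h$ is within $\eta\le1$ of a constant vector field $p$ with $|p|\le1$, then
\[
\lambda_Q(h)\le\tfrac12b_LL^2|p|^2+C_L(\eta|p|+\eta^2+|p|^4).
\]
\end{lemma}
\begin{proof}
The first bound is (L1). For the second, expand the even function $\lambda_Q$ at zero. By symmetry, the horizontal and vertical sums of the gradient in $Q$ are uncorrelated, and each has variance $\beta_LL(L-1)$. There remain $L$ edges in each direction, each of variance at most $\beta$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t.spin}]
Let $\psi(z)=\log_+\big(|x|/(3+3|z|)\big)$, and let $h$ be the gradient on the spin lattice of $t(\psi(\cdot-x)-\psi)$. Then $h\perp\cL$ and $\ip Jh=2t\log|x|+O(1)$. Enlarge $\cL'$ by dropping the constraints in the at most two squares that surround $0$ or $x$, so that $J\in\cL'$. Completing the square and using (L3),
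\[
f_\cL(kJ)=e^{-k\ip Jh+\beta|h|^2/2}f_\cL(kJ-\beta h)\le e^{-k\ip Jh}\,\E_{\cL'}e^{\ip\ell h}.
\]
At distance $r$ from $0$ or $x$ we have $|p|=O(1/r)$ and $\eta=O(1/r^2)$. The exceptions are the $O(|x|)$ squares on the edge of the support, and each of them contributes $O(|x|^{-2})$. The errors in Lemma \ref{l.cut} are therefore summable, and
\[
\log f_\cL(kJ)\le(-2kt+2\pi b_Lt^2)\log|x|+O(1),
\]
uniformly in the box. Take $t=k/(2\pi b_L)$, and then let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t.max}]
Write $\Psi_n(v)=\ip{\dd\Psi_n}h$, where $-h$ is the gradient of the potential kernel centred at $v$, restricted to distance $4n$. Lemma \ref{l.cut} and (L3) give $\E e^{t\Psi_n(v)}\le Cn^{t^2b_L/4\pi}$. Hence $\P(\Psi_n(v)\ge\alpha\log n)\le Cn^{-\pi\alpha^2/b_L}$, and a union bound finishes the proof.
\end{proof}

These bounds, together with the symmetry of $\Psi_n$, prove both theorems when $\be=0$. In Sections \ref{s.level}--\ref{s.max} we assume that $b:=\be>0$.

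\section{Scaling limit of level sets}\label{s.level}

Let $D$ be either a bounded simply connected domain with piecewise smooth boundary, or a cone with apex $0$ and angle less than $2\pi$. Let $V_n\subset\Z^2$ be finite sets whose complements are connected, diagonal steps being allowed. Assume that the complements of $V_n/n$ converge to that of $D$ in the Hausdorff sense (locally, if $D$ is a cone). The Green functions then converge to $G_D$.

The field $\Psi$ has zero boundary conditions on $V_n$. We rescale space by $1/n$ and write $\Psi(g)=n^{-2}\sum_vg(v/n)\Psi(v)$. Let $\rho_{x,\delta}$ be a fixed smooth radial probability density, rescaled so that its support is $B(x,\delta)$.

\subsection{The Markov property in the limit.}
\begin{lemma}\label{l.markov}
Let $U$ be a bounded open set with $\overline U\subset D$, and let $u\in C_c^\infty(U)$. Let $\mathcal G_n$ be generated by the field outside $U$. Then $\E[e^{Y_u}\mid\mathcal G_n]\to\exp(\frac b2\int|\nabla u|^2)$ in $L^1$.
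\end{lemma}
\begin{proof}
Put $v=b\int|\nabla u|^2$. Lemma \ref{l.cut} gives $\limsup\log\E e^{Y_u}\le v/2$, so $\limsup\Var Y_u\le v$ by (L1).

Write $u=\sum u_i$, with each $u_i$ supported in an open square contained in $U$. Along a subsequence, $w\mapsto b\int|\nabla w|^2-\lim\Var Y_w$ is a nonnegative quadratic form on the span of the $u_i$. By Theorem \ref{t.input} and (L3) it vanishes at each $u_i$, so it vanishes identically. Thus $\Var Y_u\to v$. The same holds for the field with zero boundary conditions on $U$.

By (L2), the variance of $Y_u$ given $\mathcal G_n$ is then at least $v-o(1)$, under any linear tilt. Hence $m_n=\E[Y_u\mid\mathcal G_n]$ tends to $0$ in $L^2$, and $\E[e^{Y_u}\mid\mathcal G_n]\ge e^{m_n+v/2-o(1)}$. The left side has expectation at most $e^{v/2}+o(1)$, and the lemma follows.
\end{proof}

Given $g$, approximate $G_Dg$ in energy by some $u\in C_c^\infty(D)$ and bound $\Psi(g)-Y_u$ by (L1). This shows that $\Psi$ converges, together with its Laplace transforms, to the GFF $\Phi$ with covariance $bG_D$. Tightness in a local negative Sobolev space also follows from (L1).

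\subsection{Sign clusters are thin.}
In the next lemma, $\varphi=\varphi^O$ for a fixed $a\in\frac12\Z$. The set $O$ is obtained from the metric graph of $V_n$ by removing a closed set, each component of which meets the boundary. All bounds are uniform in $O$.

\begin{lemma}\label{l.thin}
Suppose that $\dist(x,O^c)\le3\delta$. Then $\|\varphi(\rho_{x,\delta})\|_{L^2}\le C$ for large $n$. Moreover, given $R,\delta',\eta>0$, for all small enough $\delta$ and then all large $n$,
\[
\E[\varphi(\rho_{x,\delta})\varphi(\rho_{y,\delta'})]\le\eta\qquad\text{whenever }x,y\in B(0,R).
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{e.dom} and the Beurling estimate.

Let $D'$ be the union of $D$ and a ball $B(0,R')$ with $R'$ much larger than $R$ and $\delta'$, and enlarge $V_n$ accordingly. By \eqref{e.dom}, the part of $\rho_{y,\delta'}$ in $B(x,r)$ contributes at most $\eta/2$ if $r$ is small. Let $f$ be the remaining part. For a sign cluster $\mathcal C$, let $\nu_{\mathcal C}(f)$ be the contribution of $\mathcal C$ to $|\varphi|(f)$, and set
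\[
S=\sum_{\mathcal C:\ \mathcal C\text{ has a vertex in }B(x,\delta)}\nu_{\mathcal C}(f)^2 .
\]
The signs are independent, so Cauchy--Schwarz gives
\[
\E[\varphi(\rho_{x,\delta})\varphi(f)]=\E\sum_{\mathcal C}\nu_{\mathcal C}(\rho_{x,\delta})\nu_{\mathcal C}(f)\le C(\E S)^{1/2}.
\]
By (M), it suffices to bound $\E S$ for the field $\varphi'$ on the whole of $D'$.

Fix $m$ and radii $r/4>s_1>\dots>s_m>\delta$, and put
\[
A=\big\{\varphi'(\rho_{x,s_i})\ge-C_1\sqrt m\ \text{ for all }i\big\}.
\]
Condition on the sign cluster $\mathcal C$ of a given vertex, and on the field on it. Suppose that $\mathcal C$ is positive and contributes to $S$. It then joins $B(x,\delta)$ to distance $r$, and the field off $\mathcal C$ is $\varphi^{D'\setminus\mathcal C}$. By \eqref{e.dom} and Beurling, the $m$ averages of the latter have bounded variance. So $A$ has conditional probability at least $1/2$ if $C_1$ is a large constant.

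Let $S^+$ be the part of $S$ coming from positive clusters. Expand one factor $\nu_{\mathcal C}(f)$ as a sum over vertices and apply the preceding bound to each term. We get
\[
\E S=2\E S^+\le4\,\E[S^+\mathbf 1_A]\le4\|\varphi'(f)\|_{L^4}^2\,\P(A)^{1/2}.
\]
The norm is bounded in terms of $R'$ and $\delta'$. Finally, $\varphi'$ is dominated by $\Psi^{D'}+\frac12$, and $\Psi^{D'}$ converges to a GFF with $b>0$. If the $s_i$ decrease fast enough, the $m$ averages of this GFF have huge variances and are almost uncorrelated. Then $\P(A)\le2^{1-m}$ for large $n$, uniformly in $x$ by compactness. Take $m$ large.
\end{proof}

\subsection{Boundary values of a level set.}
Fix $a\in\frac12\Z$ with $a>0$. Choose any set of boundary points and any set $\Omega_n$ of edges. Let $K_n$ be the closure of the set of points reached from the chosen boundary points by paths in $\Omega_n\cap\{\widetilde\Psi<a\}$. This is the analogue of a first passage set \cite{ALS}. Let $(\Phi,K)$ be a subsequential limit of $(\Psi,K_n)$, for local Hausdorff convergence of $K_n$. Let $w_K(z)$ be the probability that Brownian motion from $z$ leaves $D\setminus K$ at a point of $K$.

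\begin{proposition}\label{p.local}
There is a distribution $\Phi_K$, harmonic off $K$, such that given $(K,\Phi_K)$, the field $\Phi-\Phi_K$ is a centred GFF with covariance $bG_{D\setminus K}$. Almost surely, $\Phi_K\le a$ as a distribution, and $\Phi_K\le aw_K$ off $K$.
\end{proposition}
\begin{proof}
Whether $K_n$ meets $\overline U$ is determined by the field outside $U$. Apply Lemma \ref{l.markov} to sets exhausting a given open set $U$. In the limit, the projection of $\Phi$ on $H^1_0(U)$ is independent of the pair formed by the event $\{K\cap U=\emptyset\}$ and the harmonic part of $\Phi$ in $U$. Thus $K$ is a local set in the sense of Schramm and Sheffield. Their results \cite[Section 3]{SS} give the decomposition, and show that $\Phi_K$ tends to zero at the points of $\partial D\setminus K$. The last inequality will therefore follow from $\Phi_K\le a$ and the maximum principle.

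Let $g\in C_c^\infty(D)$ be a probability density. Fix $m$, $R$ and small $\delta_1>\dots>\delta_m$. Start a Brownian motion from $g$, and stop it when it is within $2\delta_j$ of $K\cup\partial D$ or leaves $B(0,R)$. Let $g_j$ be the law of the stopping point convolved with $\rho_{0,\delta_j}$, and put $\bar g=\frac1m\sum_jg_j$. By harmonicity, $\Phi_K(g_j)=\Phi_K(g*\rho_{0,\delta_j})$, which tends to $\Phi_K(g)$ as $\delta_j\to0$. By Jensen's inequality,
\[
\E(\Phi_K(\bar g)-a)_+\le\E(\Phi(\bar g)-a)_+ .
\]
It suffices to make the right side arbitrarily small, with $\delta_1$ arbitrarily small.

Define $\bar g^n$ in the same way from $K_n$. The stopping time is monotone in $\delta_j$. So, for $\delta_j$ outside a countable set, $\bar g^n\to\bar g$ in a coupling in which $(\Psi,K_n)$ converges almost surely. Given the exploration, $\widetilde\Psi\le a$ on $K_n$ and on the whole boundary of its complement $O$. Hence $\Psi$ is conditionally dominated by $a+\varphi^O$, and by Fatou's lemma
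\[
\E(\Phi(\bar g)-a)_+\le\limsup_n\ \sup_{K_n}\|\varphi^O(\bar g^n)\|_{L^2}.
\]
Consider first the paths stopped on $\partial B(0,R)$. The corresponding part of $g_j$ has $G_D$-energy at most $\ip g{(G_D-G_{D\cap B(0,R)})g}$. Both this energy and the mass of that part tend to $0$ as $R\to\infty$, uniformly in $K_n$. By \eqref{e.dom} it is negligible.

The other part of $g_j$ is a mixture of densities $\rho_{x,\delta_j}$ with $x$ within $3\delta_j$ of $O^c$. Choose $\delta_2,\dots,\delta_m$ successively, each small enough. By Lemma \ref{l.thin}, these $m$ parts have bounded variances and pairwise covariances at most $1/m$. Their average has $L^2$ norm at most $C/\sqrt m$, which concludes the proof.
\end{proof}

\section{Lower bound on the two-point function}\label{s.lower}

\subsection{Reduction to a crossing probability.}
Fix $\omega\in(\pi,2\pi)$. View $x$ as a complex number, and let
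\[
D_x=\Big\{z:\ \Big|\arg\frac z{z-x}-\pi\Big|<\frac\omega2\Big\},\qquad \zeta(z)=\log\frac z{z-x}-i\Big(\pi-\frac\omega2\Big),
\]
with arguments in $(0,2\pi)$. The domain $D_x$ is a union of two discs, with corners at $0$ and $x$. The map $\zeta=s+iy$ sends it conformally onto the strip $\mathsf S=\R\times(0,\omega)$.

Let $V$ be the largest connected set of faces contained in $D_x$. Its boundary is a closed lattice walk. Split it, at two vertices within bounded distance of $0$ and $x$, into a \emph{top} and a \emph{bottom} arc, which follow the two sides of the strip. Let $\mathcal E$ be the event, for the field with zero boundary conditions on $V$, that no path in $\{\widetilde\Psi<\frac12\}$ joins the top to the bottom.

\begin{lemma}\label{l.reflect}
$\sqrt{-\log\E^{Vil}_\beta[\cos(\theta_0-\theta_x)]}\le\sqrt{-\log\P(\mathcal E)}+C(\beta,\omega)$.
\end{lemma}
\begin{proof}
By (L4), we may replace $J$ in \eqref{e.dual} by the unit current along the bottom arc, at a bounded cost in $\sqrt{-\log f_\cL}$. By (L3), we may then restrict to heights vanishing off $V$. The ratio becomes $Z_{0,1}/Z_{0,0}$, where $Z_{0,j}$ is the partition function on $V$ with boundary value $0$ on the top and $j$ on the bottom.

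On $\mathcal E$, keep the clusters of the top in $\{\widetilde\Psi<\frac12\}$, and replace $\widetilde\Psi$ by $1-\widetilde\Psi$ everywhere else. This is a weight-preserving bijection onto the configurations with boundary values $(0,1)$. So $Z_{0,1}/Z_{0,0}=\P(\mathcal E)$.
\end{proof}

For the real-valued field, the analogous probability is computed in \cite{LW}.

\subsection{One range of scales.}
Given $\delta>0$, let $K_x$ be the closure of the set reached from the top by paths in $\{\widetilde\Psi<\frac12\}$, using only edges whose endpoints in $V$ have $y\ge\delta$. We describe subsets of $D_x$ in the coordinates $(s,y)$.

\begin{proposition}\label{p.window}
For every $\eps>0$ there are $\delta,M,T$ such that, whenever $|t|\le\log|x|-T$,
\[
\P\big(K_x\cap([t,t+M]\times[0,\tfrac32\delta])=\emptyset\big)\ge\exp\Big(-\Big(\frac1{2b\omega}+\eps\Big)M\Big).
\]
\end{proposition}
\begin{proof}
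It suffices to prove a strict inequality for the lower limit along every sequence with $\log|x|-|t|\to\infty$. Centre at the nearer corner and rescale by $n=|x|e^{-|t|}$. Along a subsequence, the domain converges to a cone or to a union of two discs, and $\zeta-t$ converges to a conformal map onto $\mathsf S$. Apply Proposition \ref{p.local} with $a=\frac12$, and transport the limit to $\mathsf S$. The set $K$ contains the top side and lies in $\{y\ge\delta\}$. Put
\[
G=G_{\mathsf S},\qquad R_K(f,f')=\ip f{(G-G_{\mathsf S\setminus K})f'}.
\]
For nonnegative $f,f'$ we have $0\le R_K(f,f')\le\ip f{Gf'}$.

\smallskip\noindent\textbf{Step 1. The change of measure.}
Let $u=u(y)$ be smooth and concave, with $u(0)=0$ and $u=1-y/\omega$ on $[\delta,\omega]$, and with $g=-u''$ supported in $(\delta/2,\delta)$. Then $Gg=u$ and $\int yg\,dy=1$. The function $w_K-(G-G_{\mathsf S\setminus K})g$ is bounded and harmonic off $K$. It equals $y/\omega$ on $K$ and on the bottom side, so it equals $y/\omega$ everywhere. Let $g_I$ be the restriction of $g$ to $s\in I$, for a bounded interval $I$. Proposition \ref{p.local} gives
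\begin{equation}\label{e.key}
\Phi_K(g_I)\le\tfrac12\ip{w_K}{g_I}=\tfrac12R_K(g,g_I)+\frac{|I|}{2\omega}.
\end{equation}
Let $h=g_{[-\ell,M+\ell]}$, with $\ell=\ell(\delta)$ chosen below, and let $\Q$ be the law tilted by $e^{\Phi(h)/b}$. On $\sigma(K,\Phi_K)$,
\begin{equation}\label{e.RN}
\frac{d\Q}{d\P}=\exp\Big(\frac{\Phi_K(h)}b-\frac{R_K(h,h)}{2b}\Big)\le\exp\Big(\frac{M}{2b\omega}+C_\delta\Big).
\end{equation}
Here we used \eqref{e.key} and the bound $R_K(g-h,h)\le\ip{g-h}{Gh}\le C_\delta$, which holds because $G$ decays exponentially along the strip.

\smallskip\noindent\textbf{Step 2. Under $\Q$, the set $K$ stays away from the bottom.}
For an integer $-1\le i\le M$, let $W_i=[i,i+1]\times[0,2\delta]$ and $f=g_{[i-1,i+2]}$. Choose $\ell\ge2$ so that $\ip{g-h}{Gf}\le1$ for all such $i$. Let $\Q'$ be the tilt with source $h-f/2$ in place of $h$. On $\sigma(K,\Phi_K)$, by \eqref{e.key} and $f\le h$,
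\begin{align*}
b\log\frac{d\Q'}{d\Q}&=-\tfrac12\Phi_K(f)+\tfrac12R_K(h,f)-\tfrac18R_K(f,f)\\
&\ge\tfrac14R_K(h,f)-\tfrac14R_K(g-h,f)-\tfrac18R_K(f,f)-\frac3{4\omega}\ \ge\ \tfrac18R_K(f,f)-1 .
\end{align*}
Consequently $\E_\Q\exp(R_K(f,f)/8b)\le e^{1/b}$.

Now $R_K(f,f)$ is the Dirichlet energy of a continuous function that equals $Gf$ on $K$ and vanishes on the bottom side. On $[i-\frac12,i+\frac32]\times[\delta,1]$ we have $Gf\ge c$, with $c$ independent of $\delta$. This follows from $\int yg\,dy=1$ and from $G(z,z')\ge cyy'/((s-s')^2+y^2)$, valid for $y'\le y\le1$ and $|s-s'|\le3$.

Suppose that $K$ contains a point of $W_i$. Every circle about that point with radius in $(3\delta,\frac12)$ meets both $K$ and the bottom side. Integrating over these circles gives $R_K(f,f)\ge c\log(1/\delta)$ for small $\delta$. Hence
\[
\Q(K\cap W_i\neq\emptyset)\le C\delta^{c},
\]
with constants independent of $\delta$ and $M$.

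\smallskip\noindent\textbf{Step 3. Conclusion.}
The discrete laws tilted by the same source converge to $\Q$, and they satisfy FKG. Avoiding $W_i$ is an increasing event. Therefore, with $\Q$-probability at least $(1-C\delta^c)^{M+2}$, the set $K$ avoids the interior of $\bigcup_iW_i$. By \eqref{e.RN}, the lower limit of the probability in the statement is at least
\[
(1-C\delta^c)^{M+2}\exp\Big(-\frac M{2b\omega}-C_\delta\Big).
\]
Choose $\delta$ small, and then $M$ large.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{t.spin}.}
Increase $T$ so that the image of every edge meeting $\{|s|\le\log|x|-T\}$ has diameter less than $\delta/2$. The other edges lie within distance $Ce^T$ of $0$ or $x$. Let $A_0$ be the event that $\widetilde\Psi$ reaches $\frac12$ on each of them. It is increasing, and its probability is bounded below independently of $x$, by (L1) and FKG.

Cover $[-\log|x|+T,\log|x|-T]$ by at most $2\log|x|/M+1$ intervals $[t,t+M]$. Suppose that $A_0$ and all the corresponding events of Proposition \ref{p.window} occur. A path from top to bottom in $\{\widetilde\Psi<\frac12\}$ could not use the edges near the corners. Just before its first visit to a vertex with $y<\delta$, it would be at a point of $K_x$ with $y<\frac32\delta$, which is excluded. So $\mathcal E$ occurs. By FKG,
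\[
\limsup_{|x|\to\infty}\frac{-\log\P(\mathcal E)}{\log|x|}\le\frac1{b\omega}+2\eps .
\]
Apply Lemma \ref{l.reflect}, and let $\eps\to0$ and $\omega\to2\pi$. This proves the case $k=1$. The general case follows from (L4). \qed

\section{Maximum of the integer-valued GFF}\label{s.max}

Put $\gamma=\sqrt{2b/\pi}$ and fix a small $\eta>0$. We use a branching argument, as is done for the real-valued field in \cite{BDG}, with level sets in place of the Gaussian decomposition.

\smallskip\noindent\textbf{Step 1. Holes at height $k$.}
Take $D=(-1,1)^2$ and a large integer $k$. Let $K_n$ be the closure of the cluster of the whole boundary in $\{\widetilde\Psi<k\}$, and let $K$ be a subsequential limit. For $z\in[-\frac12,\frac12]^2$ put $r=\dist(z,K)$. By the Koebe estimate,
\[
\ip{\rho_{z,\delta}}{G_{D\setminus K}\rho_{z,\delta}}\le\tfrac1{2\pi}\log_+(r/\delta)+C .
\]
Take $t=4/\gamma$, so that $t^2b/4\pi=2$. Proposition \ref{p.local} gives
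\[
c\,\delta^{-2}\le\E e^{t\Phi(\rho_{z,\delta})}\le Ce^{tk}\,\E[(1\vee r/\delta)^2].
\]
Letting $\delta\to0$, we get $\E r^2\ge ce^{-4k/\gamma}$, with $c$ independent of $k$.

Given $K_n$, the field $\Psi-k$ is symmetric off $K_n$. So for fixed $\sigma>0$, as $k\to\infty$,
\[
\P(r>e^{-\sigma k})\le2\P\big(\Phi(\rho_{z,e^{-\sigma k}})\ge k\big)\le\exp\Big(-\frac{2k}{\gamma^2\sigma}+o(k)\Big).
\]
The function $2\sigma+2/(\gamma^2\sigma)$ has its unique minimum, equal to $4/\gamma$, at $\sigma=1/\gamma$. Split the range of $-k^{-1}\log r$ into finitely many pieces, all short except for an unbounded one on which $r^2\le e^{-6k/\gamma}$. It follows that values outside $[1/\gamma-\eta,1/\gamma+\eta]$ contribute $o(e^{-4k/\gamma})$ to $\E r^2$. Therefore
\[
\P\big(r\ge e^{-(1/\gamma+\eta)k}\big)\ge ce^{-(2/\gamma+2\eta)k}.
\]
Let $L=\lceil e^{(1/\gamma+3\eta)k}\rceil$, and place $cL^2$ well-separated translates of $\Lambda_n$ in the central part of $\Lambda_{Ln}$. Let $N\le L^2$ count those which, with their boundary edges, avoid $K_{Ln}$. Then $\liminf_n\E N\ge ce^{4\eta k}$. Fix $k$ and $n_0$ so that $\E N\ge4$ for all $n\ge n_0$.

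\smallskip\noindent\textbf{Step 2. Iteration.}
Let $p_n(m)=\P(\max|\Psi_n|\ge m)$, which increases with $n$ by (M). Given $K_{Ln}$, the field $|\Psi_{Ln}-k|$ dominates $N$ independent copies of $|\Psi_n|$, again by (M). By symmetry,
\[
p_{Ln}(m+k)\ge\tfrac12\E\big[1-(1-p_n(m))^N\big].
\]
If $p_n(m)\ge L^{-2}$, the right side is at least $\frac14L^{-2}\E N\ge L^{-2}$. By induction, $p_{L^jn_0}(jk)\ge L^{-2}$ for all $j$.

The box $\Lambda_n$ contains a diverging number of disjoint boxes of size $n^{1-\eta}$. Use (M) once more, and recall that $\eta$ was arbitrary. We obtain $p_n((\gamma-\eta)\log n)\to1$ for every $\eta>0$. By symmetry, $F_n(m):=\P(\max\Psi_n\le m)$ satisfies
\begin{equation}\label{e.half}
\limsup_nF_n\big(\lfloor(\gamma-\eta)\log n\rfloor\big)\le\tfrac12\qquad\text{for every }\eta>0.
\end{equation}

\smallskip\noindent\textbf{Step 3. From probability $1/2$ to probability $1$.}
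We show that $F_n$ is log-concave, by a version of Sheffield's cluster swapping \cite{Sh}. Take two independent fields with boundary values $1$ and $-1$, and let $H$ be their difference on the metric graph. Keep their sum. Replace $H$ by $H-2$ on the cluster of the boundary in $\{H>1\}$, and by $-H$ elsewhere.

This map preserves the parity of $H$ at the vertices, and it is a weight-preserving bijection onto pairs with boundary value zero. It does not increase $|H|$ at any vertex, so it does not increase the larger of the two fields. Hence $F_n(m-1)F_n(m+1)\le F_n(m)^2$.

By Section \ref{s.upper}, $F_n(\lceil(\gamma+\eta)\log n\rceil)\to1$. With \eqref{e.half} and log-concavity, for $\eps>\eta$,
\[
\limsup_nF_n\big(\lfloor(\gamma-\eps)\log n\rfloor\big)\le2^{-\eps/2\eta}.
\]
Letting $\eta\to0$ proves Theorem \ref{t.max}. \qed

\section{Sharp asymptotics at low temperature}\label{s.low}

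In this section $c$ and $C$ are absolute constants, and $\beta$ is large.

\subsection{The lower bounds.}
Take $L=\lfloor e^{\beta/2}\rfloor$. Since $-\Delta\le8$,
\[
Z_L\le\Big(\sum_{j\in\Z}e^{-\pi^2\beta j^2/4}\Big)^{L^2}=1+O(e^{-c\beta}).
\]
A dipole on an edge $e$ has weight $e^{-2\pi^2\beta R(e)}$, where $R(e)$ is the effective resistance of $e$ in $Q_L$. By Foster's theorem, $\sum_eR(e)=L^2-1$. So the average of $R(e)$ over the edges in either direction is $\frac12(1+1/L)$. Keeping only single dipoles and using Jensen's inequality, we get
\[
Z_L\Var^{Coul}_{Q_L}\ip q{x_1}\ge2L(L-1)e^{-\pi^2\beta(1+1/L)},\qquad Z_L\ge1+4L(L-1)e^{-\pi^2\beta(1+1/L)}.
\]
Now $\beta-\be\ge\beta-b_L=(1-1/L)(\beta-\beta_L)$. Also $Z_{jL}\ge Z_L^{j^2}$, by restricting to charges that are neutral in each subsquare and using Rayleigh monotonicity. With \eqref{e.coul}, this proves both lower bounds in Theorem \ref{t.low}.

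\subsection{Molecules.}
For a finitely supported neutral $q$, let
\[
\|q\|^2=\ip q{(-\Delta_{\Z^2})^{-1}q}=\sup_u\big(2\ip qu-|\dd u|^2\big)\ge\tfrac18|q|^2 .
\]
A \emph{molecule} is a nonzero, finitely supported, neutral function $\rho:\Z^2\to\Z$. Let $d(\rho)\geq1$ be the diameter of its support; distances are in the sup norm. Fix a large $M$. Two molecules are \emph{separated} if their supports are at distance at least $M\min(d(\rho),d(\rho'))^{3/2}$. A molecule is \emph{irreducible} if it is not a sum of two or more pairwise separated molecules. These notions, and the counting in Lemma \ref{l.entropy}, are adapted from \cite{FS}.

\begin{lemma}\label{l.unique}
Every finitely supported neutral $q:\Z^2\to\Z$ is, in exactly one way, a sum of pairwise separated irreducible molecules.
\end{lemma}
\begin{proof}
For existence, take a decomposition into pairwise separated molecules with the largest number of terms.

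Given two decompositions, join a molecule of the first to a molecule of the second when their supports meet. By separation, each molecule has at most one neighbour whose diameter is at least its own. The graph is therefore a forest. Label each edge by the total charge on the corresponding intersection. The labels sum to zero at each vertex, so they all vanish. Thus the intersections inside a given molecule are pairwise separated molecules. By irreducibility there is only one.
\end{proof}

\begin{lemma}\label{l.orth}
For pairwise separated molecules and real coefficients,
\[
\Big\|\sum t_\rho\rho\Big\|^2\ge(1-C/M)\sum t_\rho^2\|\rho\|^2 .
\]
\end{lemma}
\begin{proof}
Say that $\rho$ has class $j$ if $2^j\le d(\rho)<2^{j+1}$. Let $B_\rho$ be the box of radius $M2^{3j/2}/10$ about a point of $\supp\rho$. The boxes of class $j$ are disjoint, and each avoids all other molecules of class at least $j$. If $v$ is harmonic in $B_\rho$, then
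\begin{equation}\label{e.harm}
|\ip\rho v|\le\eps_j\|\rho\|\,|\dd v|_{\ell^2(B_\rho)},\qquad\eps_j=C2^{-j/2}/M .
\end{equation}
To see this, subtract a constant from $v$ and cut it off at distance $2^j$ from $\supp\rho$. The result has the same pairing with $\rho$, and its energy is at most $C4^j\max|\dd v|^2$, the maximum being taken near $\supp\rho$. The mean value inequality for $\dd v$ in $B_\rho$ then gives \eqref{e.harm}.

Let $\sigma_j$ and $\sigma_{\ge j}$ be the parts of the sum of class $j$ and of class at least $j$. Put $U_j=\|\sigma_{\ge j}\|$ and $D_j^2=\sum_{\text{class }j}t_\rho^2\|\rho\|^2$, and write $G=(-\Delta_{\Z^2})^{-1}$. Apply \eqref{e.harm} to $v=G(\sigma_{\ge j}-t_\rho\rho)$ and to $v=G\sigma_{\ge j+1}$. Summing over the disjoint boxes,
\[
|\ip{\sigma_j}{G\sigma_{\ge j}}-D_j^2|\le\eps_jD_j(U_j+D_j),\qquad|\ip{\sigma_j}{G\sigma_{\ge j+1}}|\le\eps_jD_jU_{j+1}.
\]
The two scalar products add up to $U_j^2-U_{j+1}^2$. Hence $U_j^2\ge(1-C\eps_j)(D_j^2+U_{j+1}^2)$. Iterate, using $\sum_j\eps_j\le C/M$.
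\end{proof}

\begin{lemma}\label{l.entropy}
An irreducible molecule satisfies $d(\rho)\le M^{C\|\rho\|^2}$. There are at most $M^{CE}$ irreducible molecules with $0\in\supp\rho$ and $\|\rho\|^2\le E$.
\end{lemma}
\begin{proof}
For $r\ge1$, partition $\supp\rho$ into the least possible number $n(r)$ of parts of diameter at most $r$. For $r<d(\rho)$, call a part \emph{isolated} if it is at distance at least $Mr^{3/2}$ from the rest of the support. Let $i(r)$ be the number of isolated parts. By irreducibility, each of them has nonzero charge.

Join two parts if their distance is less than $Mr^{3/2}$. The parts that are not isolated can be grouped into stars with at least two vertices each, so
\begin{equation}\label{e.merge}
n(5Mr^{3/2})\le\tfrac12\big(n(r)+i(r)\big).
\end{equation}

To an isolated part attach the function that equals the sign of its charge up to distance $r$, and decreases linearly in absolute value to zero at distance $2r$. This function has bounded energy, and its pairing with $\rho$ is at least $1$. Its gradient lives at distance between $r-1$ and $2r+1$ from $\supp\rho$. Sum these functions over all isolated parts, with $r$ in a geometric sequence of ratio $2$. The gradients have bounded overlap, so $\sum_ri(r)\le C\|\rho\|^2$. Averaging over such sequences,
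\[
I:=\int_0^{\log_2d(\rho)}i(2^t)\,dt\le C\|\rho\|^2 .
\]
Let $A$ be the same integral with $n$ in place of $i$. By \eqref{e.merge} and a change of variables, $A\le n(1)\log_2(5M)+\frac34(A+I)$. Since $n(1)\le|\rho|^2\le8\|\rho\|^2$, we get
\[
\log_2d(\rho)\le A\le C\|\rho\|^2\log M .
\]

The support is encoded by the dyadic squares of side at most $4d(\rho)$ that meet it. They form at most four trees near the origin, with $O(A+|\rho|^2)$ vertices in all and at most four children per vertex. This leaves at most $M^{CE}$ supports. Since $|\rho|^2\le8E$, each carries at most $C^E$ molecules.
\end{proof}

We also need a gap in the energies:
\begin{equation}\label{e.gap}
\|\rho\|^2=\tfrac12\ \text{ for a nearest-neighbour dipole},\qquad\|\rho\|^2\ge0.6\ \text{ otherwise}.
\end{equation}
Indeed, $|\rho|^2$ is even. If it is at least $6$, then $\|\rho\|^2\ge\frac34$. If it is $4$, then $\ip\rho{-\Delta\rho}\le24$, and Cauchy--Schwarz gives $\|\rho\|^2\ge\frac23$. If it is $2$, then $\|\rho\|^2$ is an effective resistance in $\Z^2$, equal to $\frac12$ for neighbours and at least $2/\pi$ otherwise.

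\subsection{The upper bounds.}
Fix any $L$, and give the neutral $q\in\Z^{Q_L}$ the weight $e^{-2\pi^2\beta\|q\|^2}$. Denote the partition function and the variance by $Z^*$ and $\Var^*$. We have $\|q\|^2\le\ip q{(-\Delta_{Q_L})^{-1}q}$. Hence $Z_L\le Z^*$, and $\Var^{Coul}_{Q_L}\le\Var^*$ by (L3).

Take $M=e^{c_0\beta}$ with $c_0$ small. Let $\mathcal P$ contain one member of each pair $\pm\rho$ of irreducible molecules in $Q_L$. Write $\rho\sim\rho'$ if $\rho$ and $\rho'$ are distinct and not separated.

We use the following form of the local lemma \cite{She,ScSo}. Suppose that $p_\rho\le x_\rho\prod_{\rho'\sim\rho}(1-x_{\rho'})$ for some $x_\rho\in(0,1)$. Then there is a random pairwise separated family $\cN\subset\mathcal P$ such that
\begin{equation}\label{e.shearer}
\P(S\subset\cN)=\prod_{\rho\in S}p_\rho\qquad\text{for every pairwise separated }S\subset\mathcal P.
\end{equation}
Put $x_\rho=M^{-C_2\|\rho\|^2}$. If $C_2$ is large, Lemma \ref{l.entropy} gives
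\[
\sum_{\rho'\sim\rho}x_{\rho'}\le|\supp\rho|\sum_{\rho':\,0\in\supp\rho'}\big(3Md(\rho')^{3/2}\big)^2x_{\rho'}\le\|\rho\|^2 .
\]
So $p_\rho=M^{-(C_2+1)\|\rho\|^2}$ is admissible. For a pairwise separated family $\cN$, define
\[
Z_\cN(\lambda)=\sum_{s\in\{0,\pm1\}^\cN}\Big(\prod_{\rho\in\cN} p_\rho^{-|s_\rho|}\Big)e^{-2\pi^2\beta\|q\|^2+i\lambda\ip q{x_1}},\qquad q=\sum_{\rho\in\cN}s_\rho\rho .
\]
By Lemma \ref{l.unique} and \eqref{e.shearer},
\[
Z^*=\E Z_\cN(0),\qquad Z^*\Var^*\ip q{x_1}=-\E Z_\cN''(0).
\]

Put $w_\rho=\exp(-2\pi^2\beta(1-C/M)\|\rho\|^2)$, with $C$ from Lemma \ref{l.orth}, and $z_\rho=2w_\rho/p_\rho$. For small $c_0$ we have $z_\rho\le e^{-c\beta}$. By Lemma \ref{l.orth}, the energy left after extracting the factors $w_\rho^{s_\rho^2}$ is a nonnegative quadratic form in $s$. Hence there is a centred Gaussian vector $(\xi_\rho)_{\rho\in\cN}$ such that
\begin{equation}\label{e.cos}
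Z_\cN(\lambda)=\E_\xi\prod_{\rho\in\cN}\big(1+z_\rho\cos(\xi_\rho+\lambda\ip\rho{x_1})\big).
\end{equation}
All the factors are positive. In particular, by \eqref{e.shearer},
\begin{equation}\label{e.Z}
Z^*\le\E\prod_{\rho\in\cN}(1+z_\rho)\le\exp\Big(\sum_{\rho\in\mathcal P}2w_\rho\Big).
\end{equation}
Write the product in \eqref{e.cos} as $e^{-W(\lambda)}$. Since $-(e^{-W})''\le W''e^{-W}$,
\[
-Z_\cN''(0)\le(1+O(e^{-c\beta}))\,Z_\cN(0)\sum_{\rho\in\cN}z_\rho\ip\rho{x_1}^2 .
\]
For $\rho\in\cN$, \eqref{e.cos} also gives $Z_\cN(0)\le(1+z_\rho)Z_{\cN\setminus\{\rho\}}(0)$. By \eqref{e.shearer}, $\E[\mathbf 1_{\rho\in\cN}Z_{\cN\setminus\{\rho\}}(0)]\le p_\rho Z^*$. Therefore
\begin{equation}\label{e.Var}
\Var^*\ip q{x_1}\le(1+O(e^{-c\beta}))\sum_{\rho\in\mathcal P}2w_\rho\ip\rho{x_1}^2 .
\end{equation}

The set $\mathcal P$ contains one dipole for each edge, and for it $w_\rho=e^{-\pi^2\beta}(1+O(e^{-c\beta}))$. Only the horizontal dipoles contribute to \eqref{e.Var}. For the other molecules, use $|\ip\rho{x_1}|\le8\|\rho\|^2d(\rho)$, Lemma \ref{l.entropy} and \eqref{e.gap}. If $c_0$ is small, their total contribution to the sums in \eqref{e.Z} and \eqref{e.Var} is at most $L^2e^{-(\pi^2+c)\beta}$. Thus, uniformly in $L$,
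\[
\log Z_L\le4L^2e^{-\pi^2\beta}(1+O(e^{-c\beta})),\qquad\Var^{Coul}_{Q_L}\ip q{x_1}\le2L^2e^{-\pi^2\beta}(1+O(e^{-c\beta})).
\]
Letting $L\to\infty$ and using \eqref{e.coul} completes the proof of Theorem \ref{t.low}. \qed

\end{document}
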